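# Universality of the Gaussian free field around the six-vertex model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a vertex model whose weights have the symmetries of the six-vertex model with $\mathbf a=\mathbf b=1$, and are close to those of that model for some $0<\mathbf c<2$. We prove that its height function on the torus converges to a compactified Gaussian free field, with a renormalized coupling constant. The perturbed model need not be integrable, positively associated or close to free fermions. The proof classifies the scaling limits of local observables by reflection positivity, and uses this classification to deform the model into a six-vertex model, one scale at a time.

## 1 Introduction

### 1.1 Motivation

Solvable models matter largely because each is believed to represent an open set of unsolvable ones. For the six-vertex model with $\mathbf a=\mathbf b=1$ and $0<\mathbf c<2$, the prediction has two parts [KB, DSZ]. First, the height function behaves like a Gaussian free field (GFF). Second, a small symmetric change of the interaction only changes the variance of that field.

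The first part is now largely established. Duminil-Copin, Karrila, Manolescu and Oulamara [DKMO] proved that the variance on the torus is logarithmic for $1\le\mathbf c\le2$, and recorded the prediction of a GFF limit there. Convergence in the plane was proved for $\sqrt3\le\mathbf c\le2$ in [DKLM] and for $0<\mathbf c\le2$ in [OA1]. For $\mathbf c\ge1$ it implies convergence in simply connected domains [ADHLM]. All these results rest on integrability, which a generic perturbation destroys.

The second part was known near the free fermion point $\mathbf c=\sqrt2$, through the constructive renormalization of Giuliani, Mastropietro and Toninelli [GMT]. GFF limits are also known for some particular non-integrable models, such as the discrete Gaussian model at high temperature [BPR] and weighted Lipschitz functions on the triangular lattice [OA2]. Here we prove stability under all small symmetric changes of the vertex weights, at every point of the line $0<\mathbf c<2$.

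### 1.2 Definitions and main result on the torus

Fix an integer $D\ge1$ and a finite set of labels containing $0$. A *configuration* assigns a label to each edge of $\mathbb Z^2$ and an integer height $h$ to each face. Heights are taken up to an additive constant, and adjacent heights differ by at most $D$. On the $N\times M$ torus, labels and increments are periodic, and $h$ has *periods*
$$P=h(u+Ne_1)-h(u),\qquad P'=h(u+Me_2)-h(u).$$
The configuration is *balanced* if $P=P'=0$. Let $h^\circ$ be $h$ minus the affine function with the same periods and mean.

A *weight* $W$ is a real function of the four heights and four labels around a vertex. We require it to be invariant under $h\mapsto h+1$, under $h\mapsto-h$, and under the symmetries of the square. Weights form a finite-dimensional space, on which we fix a norm. A weight $W\ge0$ defines a probability measure proportional to $\prod_vW$. Its partition function is $Z(N,M)=\sum_{P,P'}Z_{P,P'}(N,M)$.

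The six-vertex weight $W_{\mathbf c}$ vanishes unless all labels are $0$ and all increments are $\pm1$. It then equals $\mathbf c$ if $h$ is constant on both diagonals, and $1$ otherwise. Put $g(\mathbf c)=\frac2\pi\arcsin\frac{\mathbf c}2$, and let $\eta_{\rm D}$ be Dedekind's function.

**Theorem 1.1 (Universality).** *Fix $\mathbf c_0\in(0,2)$. For every weight $W\ge0$ close enough to $W_{\mathbf c_0}$, there exist $\kappa>0$ and $g=g(\mathbf c_0)+O(|W-W_{\mathbf c_0}|)$ with the following properties. Let $N,M$ be even and tend to infinity with $M/N\to s\in(0,\infty)$.*

*(i) In $\ell^1(\mathbb Z^2)$,*
$$\kappa^{-NM}Z_{P,P'}(N,M)\longrightarrow \mathbf 1_{P,P'\in2\mathbb Z}\,\frac{\sqrt{g/s}}{\eta_{\rm D}(is)^2}\exp\Big[-\frac{\pi g}4\Big(sP^2+\frac{P'^2}s\Big)\Big].\tag{1.1}$$

*(ii) Conditionally on any even periods, $h^\circ(N\,\cdot)$ converges in law in $H^{-\varepsilon}$, for every $\varepsilon>0$, to the centred Gaussian field with covariance $\frac2{\pi g}(-\Delta)^{-1}$ on $\mathbb R^2/(\mathbb Z\times s\mathbb Z)$.*

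We call the limit, with the masses (1.1), the *compactified field* of coupling $g$.

**Corollary 1.2 (Logarithmic variance).** *On tori of bounded aspect ratio, as the distance $|u-v|$ tends to infinity,*
$$\mathbb E\big[(h(u)-h(v))^2\,\big|\,\text{balanced}\big]=\Big(\frac2{\pi^2g}+o(1)\Big)\log|u-v|.$$

Here are three examples, with $\lambda>0$ small.

- The six-vertex model with an extra factor $1+\lambda$ for each pair of adjacent $\mathbf c$-vertices. Use a second label, which multiplies the weight of each endpoint by $\sqrt\lambda\,\mathbf 1_{\mathbf c\text{-vertex}}$.
- Lipschitz functions on $\mathbb Z^2$ with a factor $\lambda$ for each zero increment.
- Nearest-neighbour gradient models with weight $1$ for increments $\pm1$, and arbitrary symmetric weights at most $\lambda$ for the other increments in $[-D,D]$. No convexity is required.

### 1.3 Some core ideas of the proof

Call a weight Gaussian at scale $r$ if its partition functions and gradient correlations on tori of that size are close to those of the compactified field. There are three steps.

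**The six-vertex model is Gaussian at all large scales.** Integrability enters only here, through Proposition 2.3. The spectrum described there was predicted in [ABB, KBP, DdV]; see [Koz, DKKMT] for rigorous results on particular eigenvalues. We need all low eigenvalues, so we include a proof. Widely separated spectral parameters and inner functions, which appear in that proof, are also used in [OA1].

**Local observables decay with the exponents of the free field.** This holds for any weight, over any range of scales on which it is Gaussian (Proposition 3.1), and is the main new step. We measure observables in Gowers' box norm [Gow], which obeys a chessboard estimate [FILS]. The proof is a blow-up argument in the style of [Sim]. Reflection positivity is used for a related purpose in [ADHLM].

**A perturbation can be traded for a change of $\mathbf c$.** By the second step, a symmetric perturbation is irrelevant at scale $R$ once a multiple of $\partial_{\mathbf c}W_{\mathbf c}$ is subtracted. Following the corrected direction leads from $W$ to a six-vertex weight, and hardly changes anything at scale $2R$. So $W$ is Gaussian at scale $2R$, and we iterate. No cluster expansion is needed.

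### 1.4 Further questions

Every weight in our class is reflection positive, and the proof relies on this. A repulsion between adjacent $\mathbf c$-vertices, for instance, is not covered. We also do not treat boundaries, non-zero slopes or the transition point $\mathbf c=2$.

### Organization of the paper

Section 2 introduces the box norm and the transfer matrix. Section 3 studies local observables. Section 4 carries out the induction on scales, and Section 5 deduces the main results. The Bethe ansatz is confined to Appendix A.

## 2 Basic properties

The scales $r,R,d$ are powers of $2$. The symbols $\lesssim$ and $\asymp$ hide constants. Limits of bounded sequences are taken along a fixed ultrafilter.

### 2.1 Blocks and the box norm

A *block* on a rectangle of vertices is a real function of the increments and labels on the edges leaving the rectangle. It must vanish unless the increments sum to zero around the rectangle. The *empty block* is $\prod_vW$, summed over the interior. Other blocks arise by inserting a function of the increments in this sum, or by replacing $W$ at one vertex by a weight $V$. The latter block is also denoted by $V$.

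We identify a block with the larger blocks obtained by padding it with copies of $W$. It has *size* $r$ if it fits in the $r\times r$ square centred at the origin.

The *amplitude* $\langle O_1\cdots O_k\rangle$ is the partition function of a torus with the blocks $O_i$ inserted. It may be *twisted* by $e^{i\pi(\psi P+\varphi P')}$, or restricted to given periods, as in $\langle O;P=2\rangle$.

The *box norm* $\|O\|$ is the fourth root of the amplitude of the torus made of $O$ and its three mirror images. We write $\|O\|_r$ for the box norm after padding to size $r$.

**Lemma 2.1.** *If a torus is tiled by a grid of blocks with at least two rows and two columns, its amplitude is at most the product of their norms. This holds with twists, with fixed periods, and if the top is glued to the bottom with a shift.*

*Proof.* The amplitude is the trace of a product of operators, one for each horizontal band. It is therefore at most the product of their Hilbert–Schmidt norms. The squared norm of a band is the amplitude of the band glued to its mirror image. Read from left to right, this is again a trace, of operators with Hilbert–Schmidt norms $\|O\|^2$. Twists and shifts only insert unitary operators, and fixed periods are obtained by averaging over twists. ∎

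Consequently the box norm satisfies the triangle inequality and is submultiplicative under gluing along a grid.

The transfer matrix is symmetric, so $Z(N,M)^{1/NM}$ is non-increasing in even $N$ and $M$. An empty $p\times q$ block thus has norm at most $Z(r,r)^{pq/r^2}$ whenever $r\le2\min(p,q)$.

**Lemma 2.2.** *Suppose that $Z(r,r)\lesssim1$ for $r_1\le r\le R$.*

*(i) For $O$ of size $r\in[r_1,R]$, we have $\|O\|_R\lesssim\|O\|_r$, uniformly in $R/r$.*

*(ii) Place $k$ blocks $O_i$, of sizes $d_i\in[r_1,R]$, so that each is at distance at least $C_kd_i$ from the others. Their amplitude on a torus with sides $\asymp R$ is $\lesssim\prod_i\|O_i\|_{d_i}$. If they lie in the middle half of the square of size $R$, the same bound holds for the norm of the resulting block.*

*Proof.* (i) Let $\Gamma(r,R)$ be the best constant. It is bounded for bounded $R/r$ by Lemma 2.1. Otherwise, cut the torus defining $\|O\|_R^4$ into two vertical bands. The first has width $R+r$ and contains the four copies of $O$. The second is empty, so has bounded Hilbert–Schmidt norm.

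Gluing the first band to its mirror image produces four pairs of adjacent copies of $O$, at mutual distances about $R$. Each pair is a block of size $4r$ and norm $\lesssim\|O\|_r^2$. Hence
$$\Gamma(r,R)^4\le C\,\Gamma(4r,R/2)^2,$$
and $\Gamma$ is bounded by induction on $R/r$.

(ii) Use induction on $k$. By (i), we may assume that $R$ is comparable to the diameter of the configuration. The pigeonhole principle gives $\ell\asymp R$ such that the blocks form at least two groups, with diameters much smaller than $\ell$ and mutual distances much larger. Choose a grid of mesh $\asymp\ell$ with each group well inside one cell, and apply Lemma 2.1. ∎

With $\tau_1,\tau_2$ the unit translations, define an averaging operator and the *current*:
$$\mathsf A=\prod_{i=1,2}\Big(\frac{2+\tau_i+\tau_i^{-1}}4\Big)^3,\qquad J=(J_1,J_2)=\mathsf A^2\nabla h.$$

### 2.2 Transfer matrices

Let $N$ be even, let $S$ be the shift to the right on rows of length $N$, and put $n=-P/2$. Let $T_\varphi$ be the row transfer matrix with the extra factor $\exp(\frac{i\pi\varphi}N\sum_j\alpha_j)$, where the $\alpha_j$ are the vertical increments. It is Hermitian and commutes with $n$ and $S$.

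A *level* is a tuple $(n,m,k_+,k_-)\in\mathbb Z^2\times\mathbb N^2$. Its multiplicity is the number of pairs of partitions of $k_+$ and $k_-$. Set
$$\delta_\pm=\frac{(gn\mp(m+\varphi))^2}{4g}+k_\pm-\frac1{24}.\tag{2.1}$$

A sequence $(W_j,r_j)$ with $r_j\to\infty$ *has free spectrum* if the following holds for $N\asymp r_j$ and convergent twists. Each level is matched with a space spanned by joint eigenvectors, of dimension equal to its multiplicity, on which $n$ takes the given value and
$$T_\varphi=(-1)^me^{-2\pi(\delta_++\delta_-+o(1))/N},\qquad e^{2\pi i\varphi n/N}S=(-1)^me^{-2\pi i(\delta_+-\delta_-+o(1))/N}.\tag{2.2}$$
Moreover, for each $\varepsilon>0$, finitely many levels account for all but an arbitrarily small part of $\operatorname{Tr}|T_\varphi|^{\varepsilon N}$ as $j\to\infty$.

Call $\varphi$ *generic* if the numbers $(m+\varphi)^2/2g$ are distinct modulo $1$. If $N/r_j\to a$, we obtain a limiting space $\mathcal H=\bigoplus\mathcal H_{n,m}$ with Hamiltonian $H=2\pi(\delta_++\delta_-)/a$.

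The *matrix elements* of a block are those of the band of rows containing it. If bands of bounded norm are separated by empty bands of height $\asymp r_j$, their amplitude converges to the corresponding trace on $\mathcal H$. We call this the *row representation*. There is likewise a *column representation*. Together they show that limiting amplitudes are supported on even periods, with Gaussian decay. They are therefore entire and $1$-periodic in the twists.

The compactified field has such a representation [DMS, Chapters 6 and 10]. Up to a normalizing constant,
$$\partial h(z)=\sum_ka_ke^{2\pi ikz/a},\qquad\bar\partial h(z)=\sum_k\bar a_ke^{-2\pi ik\bar z/a},\tag{2.3}$$
where $[a_k,a_l]=[\bar a_k,\bar a_l]=k\mathbf 1_{k+l=0}$ and $[a_k,\bar a_l]=0$. Each $\mathcal H_{n,m}$ is an irreducible Fock space. On it, $a_0$ and $\bar a_0$ equal $(gn\mp(m+\varphi))/\sqrt{2g}$ up to fixed signs.

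### 2.3 The input from integrability

We say that $J$ is *chiral* if the matrix elements of $NJ$ between two levels tend to zero, unless the levels have the same parity of $m$ and share the value of $\delta_+$ or of $\delta_-$.

**Proposition 2.3.** *Divide $W_{\mathbf c}$ by a suitable constant, and let $\mathbf c_j\to\mathbf c\in(0,2)$ and $r_j\to\infty$.*

*(a) The sequence $(W_{\mathbf c_j},r_j)$ has free spectrum with $g=g(\mathbf c)$.*

*(b) The current is chiral, and the matrix elements of $NJ_1$ between fixed levels are bounded.*

*(c) Let $\Lambda_n$ be the largest eigenvalue of $T_0$ for a given $n$. For $\mathbf c$ in a compact set, $N\log(\Lambda_0/\Lambda_1)=\pi g(\mathbf c)+O(N^{-\delta})$ with some $\delta>0$.*

## 3 Scaling of local observables

### 3.1 The main estimate

Fix a compact neighbourhood $I\subset(0,2)$ of $\mathbf c_0$, and let $g_*=\max_Ig<1$.

A weight $W\ge0$ is *$\varepsilon$-Gaussian at scale $r$* if the following holds for some $g\in g(I)$, after dividing $W$ by a constant. For all $N,M\in[\varepsilon r,r/\varepsilon]$ with $N$ even, and all twists in $[0,2]$:

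- **(G1)** For $0\le L\le N$, the trace of $e^{2\pi i\psi n}(e^{2\pi i\varphi n/N}S)^LT_\varphi^M$ is within $\varepsilon$ of the value given by (2.2) without error terms.
- **(G2)** Suppose $M$ is even. The twisted amplitude of at most $1/\varepsilon$ insertions of $rJ$, at mutual distances at least $\varepsilon r$, is within $\varepsilon$ of that of $r\nabla h$ for the compactified field.

The normalizing constants at scales $r$ and $2r$ have ratio $1+O(r^{-2})$. So if $W$ is $\varepsilon$-Gaussian at all scales in $[r_1,R]$, with $\varepsilon$ small, any normalization with $Z(R,R)\asymp1$ gives $Z(r,r)\asymp1$ throughout. We always use such a normalization.

A block is a *scalar* if it is invariant under $h\mapsto-h$ and under the symmetries fixing a vertex. It is a *vector* if it transforms like $\nabla_1h$ under the two reflections fixing an edge.

**Proposition 3.1.** *Let $0<x<\min(3,2/g_*)$ with $x\ne1,2$. There exist $\varepsilon,C>0$ with the following property. Let $W$ be $\varepsilon$-Gaussian at all scales in $[r_1,R]$, and let $O=\mathsf AO'$ have size $r_1$. Assume that $O$ is a scalar or a vector if $x>1$, and a scalar if $x>2$. On the torus of side $4R$, put*
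$$\ell_R(O)=|\langle O\rangle|+\mathbf 1_{x>1,\ O\text{ vector}}\,|\langle O;P=2\rangle|+\mathbf 1_{x>2}\,|\langle O;P=P'=0\rangle|.$$
*Then*
$$\max_{r_1\le r\le R}r^x\|O\|_r\le C\big(r_1^x\|O\|_{r_1}+r_1^{x-6}\|O'\|_{r_1}+R^x\ell_R(O)\big).\tag{3.1}$$
*For $x=1/2$, this holds for every block $O$ of size $r_1$, without the term in $O'$.*

**Proposition 3.2.** *For every $\varepsilon>0$, the weight $W_{\mathbf c}$ is $\varepsilon$-Gaussian with coupling $g(\mathbf c)$ at all large scales, uniformly in $\mathbf c\in I$.*

In Lemmas 3.3–3.5, $(W_j,r_j)$ has free spectrum, and continuum lengths are measured in units of $r_j$.

### 3.2 From matrix elements to norms

**Lemma 3.3.** *Suppose that $\|O_j\|_{r_j}$ is bounded. Suppose also that, for $N=16r_j$ and generic $\varphi$, the matrix elements of $O_j$ between fixed levels tend to zero. Then $\|O_j\|_{8r_j}\to0$.*

*Proof.* The torus defining $\|O_j\|_{8r_j}^4$ has two vertical bands, each containing two copies of $O_j$. Shift one of them vertically by an even integer close to $tr_j$, and let $F(t)$ be the limiting amplitude.

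For $2<t<6$ the four copies lie in separate rows. The row representation gives $F(t)=0$ for generic twists, hence for zero twist.

In the column representation, $F$ is a Fourier series in $t$. Its frequencies are differences of values of $\delta_+-\delta_-$, and the empty bands damp its terms exponentially in $\delta_++\delta_-$. Thus $F$ is analytic, and $F(0)=0$. ∎

### 3.3 The current algebra

**Lemma 3.4.** *Suppose that $J$ is chiral, and that $\lim_j\rho r_j\|J\|_{\rho r_j}$ is bounded uniformly in $\rho>0$. Write $dh$ for the limit of $r_jJ$.*

*(i) In the presence of any other separated blocks of bounded norm, amplitudes are holomorphic in the position of $\partial h$ and antiholomorphic in that of $\bar\partial h$.*

*(ii) For generic $\varphi$, the operators $\partial h,\bar\partial h$ are those of (2.3). In particular, all amplitudes of currents converge to those of the compactified field.*

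*Proof.* (i) By chirality and genericity, $dh$ preserves $\mathcal H_{n,m}$. Each of its matrix elements depends on the position as $e^{2\pi ikz/a}$ or $e^{-2\pi ik\bar z/a}$. Since $dh$ is closed, it has an expansion (2.3), in which $a_k$ and $\bar a_k$ lower $k_+$ and $k_-$, respectively, by $k$. This proves (i) away from the rows of the other blocks. The column representation proves it away from their columns. We only use blocks of size $o(r_j)$, for which these two regions cover the punctured torus.

(ii) Let $X$ be a product of other currents. By Lemma 2.2, an amplitude with currents at $z$ and $w$ is $O(|z-w|^{-2})$.

The function $\langle\partial h(z)\bar\partial h(w)X\rangle$ is holomorphic in $(z,\bar w)$ off a totally real plane, so it has no singularity there. The function $\langle\partial h(z)\partial h(w)X\rangle$ has at most a double pole. Its residue vanishes, because $h$ is single-valued around $w$. By symmetry in $z$ and $w$, the coefficient of the double pole is then constant in $w$.

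Contour integration gives
$$[a_k,\bar a_l]=0,\qquad[a_k,a_l]=k\mathbf 1_{k+l=0}K,\qquad K:=[a_1,a_{-1}],$$
inside traces against $e^{-bH}$ times any polynomial in the modes. Taking this polynomial to be the adjoint of the difference of the two sides gives operator identities. The same holds for the $\bar a_k$, with an operator $\bar K$. Both $K$ and $\bar K$ commute with all modes.

Now fix the periods on the $a\times b$ torus. The form $\langle dh\rangle$ is harmonic with known periods, so it takes its free value. The form $\langle dh(z)\partial h(w)\rangle$ is determined by its periods and its double pole. The mixed derivative $\partial_w\bar\partial_z$ of the torus Green function is a non-zero multiple of $1/ab$. Therefore, for each $n$,
$$\operatorname{Tr}(a_0\bar a_0e^{-bH})-(\text{its free value})=\frac{c_a}b\operatorname{Tr}\big((K-1)e^{-bH}\big),\qquad c_a\ne0.$$
The left side and the trace on the right are Dirichlet series in $b$, so both vanish. Hence $K=1$ on the lowest vector of $\mathcal H_{n,m}$, and likewise $\bar K=1$.

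That vector generates a Fock space, which is all of $\mathcal H_{n,m}$ by counting multiplicities. So $a_0,\bar a_0$ are scalars there, and $\langle dh\rangle$ identifies them. The amplitudes now agree with the free ones for points in distinct rows, hence for all distinct points by (i). ∎

*Proof of Proposition 3.2.* We claim that $r\|J\|_r$ is bounded. Otherwise, choose $(\mathbf c_j,r_j)$ along which it tends to infinity and dominates its values at smaller scales. The blocks $J_1/\|J_1\|_{r_j}$ have bounded norm at scale $r_j/8$. Their matrix elements tend to zero by Proposition 2.3(b). Lemma 3.3 says that their norm at scale $r_j$ tends to zero, but this norm equals $1$.

Proposition 2.3 and Lemma 3.4 now give (G1) and (G2) along every sequence. ∎

### 3.4 Classification of pointlike limits

**Lemma 3.5.** *Assume the hypotheses of Lemma 3.4, and let $x<3$. Let $O_j$ have size $o(r_j)$ and satisfy $\lim_j\|O_j\|_{\rho r_j}\lesssim\rho^{-x}$ for $\rho\le1$. Let $\Phi$ be its limit, viewed both as a family of amplitudes and as a form on the span of the levels.*

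*(i) For generic $\varphi$, the component of $\Phi$ that changes $m$ by $\mu$ vanishes unless $\mu^2/2g\le x$.*

*(ii) Suppose that $\Phi$ preserves $m$ in both representations. Then it is a Wick polynomial in the derivatives of $h$ at $0$, with at most $x$ derivatives in each monomial. Its coefficients do not depend on the torus or the periods.*

*Proof.* Let $f$ be a trigonometric polynomial with $f(0)=0$, and let $B_f$ be the commutator with $\int f\partial h\,dz$ along a row. Define $\bar B_f$ similarly. By Lemma 3.4(i), an iterated commutator applied to $\Phi$ is, inside amplitudes, an integral over nested circles of radii $\asymp\rho$.

If the functions vanish to orders $p_1,\dots,p_k$, this integral is $O(\rho^{\sum p_i-x})$ by Lemma 2.2. It therefore vanishes when $\sum p_i>x$. Pairing the commutator with its own mirror image shows that it then vanishes as a form.

(i) Suppose the component is non-zero. Apply as many operators $B_f,\bar B_f$ as possible without killing it, and call the result $\Psi$. The component $\Psi^\mu$ satisfies $[a_k,\Psi^\mu]=[a_0,\Psi^\mu]=\pm\mu(2g)^{-1/2}\Psi^\mu$ for all $k$, and likewise for $\bar a_k$.

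On each Fock space it is thus a multiple of a vertex operator, that is, it maps the lowest vector to a coherent state. Computing the norm of this state gives
$$\operatorname{Tr}\big(\Psi^*e^{-\rho H}\Psi e^{-(b-\rho)H}\big)\gtrsim(1-e^{-2\pi\rho/a})^{-\mu^2/g}.$$
By Lemma 2.2 the left side is $O(\rho^{-2x})$. This proves (i).

(ii) Let $B_p$, for $p=1,2$, correspond to $f=z^p+O(z^3)$. It extracts a Laurent coefficient, so has the same meaning in both representations. On Wick polynomials it is a non-zero multiple of differentiation with respect to $\partial^ph$.

Apply to $\Phi$ a product of operators $B_p,\bar B_p$, of the largest total order for which the result $\Psi$ can be non-zero. We claim that $\Psi$ is a constant. Given this, we subtract the corresponding Wick monomials and conclude by induction on the order.

The form $\Psi$ commutes with all modes, so it is a scalar $c(m+\varphi)$ on $\mathcal H_{n,m}$, possibly depending on $a$ and $n$. The harmonic form $\langle\Psi\,dh\rangle$ has no pole, so it is constant, and its vertical period is $\langle\Psi P'\rangle$. With $w_b(u)=e^{-\pi bu^2/ag}$, this reads
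$$\partial_\varphi\sum_mc(m+\varphi)w_b(m+\varphi)=\sum_mc(m+\varphi)w_b'(m+\varphi).$$
The sum on the left extends to an entire $1$-periodic function of $\varphi$.

For $0<\varphi<1/2$, the exponents $(m+\varphi)^2$ are distinct and in a fixed order. Divide the sum by the leading $w_b$ and let $b\to\infty$. The quotient tends to the leading coefficient, and its derivative tends to zero locally uniformly. So that coefficient is constant. Remove this term and repeat. Each $c(m+\cdot)$ is thus constant on $(0,1/2)$, and periodicity of the sum makes these constants equal.

Hence $\langle\Psi;P,P'\rangle/\langle1;P,P'\rangle$ does not depend on $(b,P')$. By the column representation, it does not depend on $(a,P)$ either. ∎

### 3.5 Proof of Proposition 3.1

Suppose that (3.1) fails along a sequence with $\varepsilon\to0$ and $C\to\infty$. Let $r_j$ attain the maximum, and normalize $\|O_j\|_{r_j}=1$. Lemma 2.2(i) gives $r_j/r_1\to\infty$. Also $\|O_j\|_{\rho r_j}\le\rho^{-x}$ for $r_1\le\rho r_j\le R$.

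We check the hypotheses of Lemma 3.5. By (G1) and the continuity theorem for Fourier–Laplace transforms, $(W_j,r_j)$ has free spectrum. The bound on $J$ follows from (G2), since $\|J\|^4$ is a four-point function. The limiting two-point function is harmonic, and is a sum of exponentials weighted by squared matrix elements. So $J$ is chiral.

If two levels have different parities of $m$, their eigenvalues of $S$ have ratio $-1+O(1/r_j)$. The matrix elements of $\mathsf AO'_j$ between them are therefore $O(r_j^{-6}\|O_j'\|_{r_1})$, which tends to zero. Even changes $\mu\neq0$ are excluded by Lemma 3.5(i), because $x<2/g$. If $x=1/2$, that lemma excludes every $\mu\ne0$ without averaging.

By Lemma 3.5(ii) and symmetry, $\Phi$ is of one of three forms:

- a constant;
- a multiple of $\partial_1h$, if $x>1$ and $O$ is a vector;
- $\alpha+\beta\,{:}|\nabla h|^2{: }$, if $x>2$.

The amplitudes in $\ell$ determine these coefficients. In the last case, this is because the conditional mean of ${:}|\nabla h|^2{:}$ on the square torus of side $a$ is $(P^2+P'^2+\text{const})/a^2$.

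If $R/r_j$ stays bounded, then $\ell_R(O_j)\to0$, so $\Phi=0$. Otherwise $\lim_j\ell_{\rho r_j}(O_j)\lesssim\rho^{-x}$ for all large $\rho$. For $\Phi\ne0$ this limit is $\gtrsim\rho^{-\lfloor x\rfloor}$, so again $\Phi=0$. Lemma 3.3 at scale $r_j/8$ now contradicts $\|O_j\|_{r_j}=1$. ∎

## 4 From local observables to universality

The aim of this section is the following result.

**Theorem 4.1.** *For $W\ge0$ close to $W_{\mathbf c_0}$, there is $g=g(\mathbf c_0)+O(|W-W_{\mathbf c_0}|)$ such that, for every $\varepsilon>0$, $W$ is $\varepsilon$-Gaussian with coupling $g$ at all large scales.*

### 4.1 The setup and two lemmas

Fix $2<x_1<x<\min(3,2/g_*)$ and put $\omega=(x-2)/4$. Take $\varepsilon_0$ so that Proposition 3.1 applies with each of the exponents $1/2$, $1-\omega$, $x-1$, $x_1$ and $x$. Take $r_0$ so that all $W_{\mathbf c}$, $\mathbf c\in I$, are $\varepsilon_0/2$-Gaussian at scales $r\ge r_0$. Constants may now depend on $r_0$.

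A weight near $W_{\mathbf c_0}$ is *good up to $R$* if it is $\varepsilon_0$-Gaussian at all scales in $[r_0,R]$.

Put $J_0=\mathsf A\nabla_1h$. Translation invariance gives
$$\langle J_0;P=2\rangle=\langle J_1;P=2\rangle=\tfrac2N\langle1;P=2\rangle.\tag{4.1}$$
So, for a good weight, Proposition 3.1 with exponent $x-1$ yields
$$\|J_0\|_r+\|J\|_r\lesssim1/r\qquad(r\le R).\tag{4.2}$$

Let $\beta_r(V)$ be the derivative, in the direction $V$, of the probability that the torus of side $4r$ is balanced. Put $O=\mathsf A(V-\alpha W)$, with $\alpha$ chosen so that $\langle O\rangle=0$ on the torus of side $4R$. Lemma 2.2 gives $|\alpha|\lesssim|V|$. Moreover $|\beta_r(V)|\lesssim r^2\|O\|_r$, and $\ell_R(O)\asymp R^{-2}|\beta_R(V)|$ for exponents above $2$. Hence
$$r^{x_1-2}|\beta_r(V)|\le C_0\big(|V|+R^{x_1-2}|\beta_R(V)|\big)\qquad(r_0\le r\le R).\tag{4.3}$$

Let $U=\partial_{\mathbf c}W_{\mathbf c}$.

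**Lemma 4.2 (Transversality).** *At $W_{\mathbf c_0}$, the sequence $r^{x_1-2}\beta_r(U)$ is unbounded.*

**Lemma 4.3 (Irrelevance).** *Let $W$ be good up to $R$, and let $\beta_R(V)=0$. Vary $W$ in the direction $V$, normalizing so that $Z(4R,4R)$ stays constant. Then every quantity in (G1) and (G2) at scale $R$ has derivative at most $C_\varepsilon|V|R^{-2\omega}$.*

We first deduce the theorem from these lemmas.

*Proof of Theorem 4.1.* By Lemma 4.2, there is $r_*$ such that $r_*^{x_1-2}|\beta_{r_*}(U)|\ge2C_0|U|$ on a neighbourhood of $W_{\mathbf c_0}$. Consider a weight in this neighbourhood that is good up to $R\ge r_*$. Apply (4.3) at $r=r_*$, first to $U$ and then to $V-bU$, where $b=\beta_R(V)/\beta_R(U)$. We get
$$|\beta_R(U)|\gtrsim R^{2-x_1},\qquad|b|\le C_1|V|,\tag{4.4}$$
with $C_1$ independent of $R$.

Let $V=W-W_{\mathbf c_0}$ be small, and consider the triangle
$$\mathcal D=\{W_{\mathbf c}+uV:\ 0\le u\le1,\ |\mathbf c-\mathbf c_0|\le C_1|V|(1-u)\}.$$
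By continuity, all its elements are good up to $r_*$. Suppose they are good up to $R$.

From any point of $\mathcal D$, decrease $u$ to $0$ along the solution of $d\mathbf c/du=-b$. By (4.4) the path stays in $\mathcal D$, and it ends at a six-vertex weight. By Lemma 4.3, the quantities in (G1) and (G2) at scale $2R$ change by $O(|V|R^{-2\omega})$ along the path. For $|V|$ small, independently of $R$, this is less than $\varepsilon_0/2$. So $\mathcal D$ is good up to $2R$, and hence at all scales.

Let $\mathbf c_R$ be the endpoint of the path started from $W$. The probability that the torus of side $8R$ is balanced is constant along the path for $2R$. It changes by $O(R^{2-x})$ along the path for $R$, by (4.5) below. The first bound in (4.4) then gives $|\mathbf c_{2R}-\mathbf c_R|\lesssim R^{x_1-x}$.

Thus $\mathbf c_R$ tends to a limit $\mathbf c_\infty=\mathbf c_0+O(|V|)$. Lemma 4.3 and Proposition 3.2, now with arbitrary $\varepsilon$, prove the theorem with $g=g(\mathbf c_\infty)$. ∎

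### 4.2 Proof of Lemma 4.2

Suppose that the sequence is bounded. For large $r$, Proposition 3.1 gives a bounded $\alpha$ such that $O=\mathsf A(U-\alpha W)$ satisfies $\|O\|_r\lesssim r^{-x_1}$ at $\mathbf c_0$.

The ratio $\|O\|_r^4/Z(2r,2r)$ is the expectation of a bounded observable on a torus with $4r^2$ vertices. Its derivative in $\mathbf c$ is $O(r^2)$. The bound on $\|O\|_r$ therefore persists for $|\mathbf c-\mathbf c_0|\le r^{-20}$.

Take an integer $B>20/\delta$, with $\delta$ from Proposition 2.3(c), and let $R=r^B$. Change $\alpha$ so that $\langle O\rangle=0$ on the torus of side $4R$. By Lemma 2.2 the change is $O(r^{-x_1})$. Now apply Proposition 3.1 with exponent $2-\zeta$, where $0<B\zeta<x_1-2$. This is allowed for large $r$ by Proposition 3.2, and gives
$$R^2\|O\|_R\lesssim R^\zeta r^{2-x_1}\to0.$$

For $N=4R$, the derivative of $N\log(\Lambda_0/\Lambda_1)$ in $\mathbf c$ is $N^2$ times a difference of two diagonal matrix elements of $O$. It is therefore $o(1)$ on our interval. But by Proposition 2.3(c), this function varies by an amount $\asymp r^{-20}$ over the interval. This is a contradiction. ∎

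### 4.3 Proof of Lemma 4.3

Assume $|V|=1$, and let $O=\mathsf A(V-\alpha W)$ be as above. Proposition 3.1 gives
$$\|O\|_r\lesssim r^{-x}\qquad(r\le R).\tag{4.5}$$
Differentiating an amplitude inserts the sum of the translates $O_v$ over all vertices $v$. Without currents, the result is $O(R^{2-x})$ by Lemma 2.1. With insertions of $RJ$, the same bound holds for the sum over those $v$ at distance at least $\eta R$ from every current. Here $\eta$ is a small constant depending on $\varepsilon$.

It remains to treat the vertices near a current, say $J_1=\mathsf AJ_0$. They replace it by $\mathsf AK$, where
$$K=\sum_{|v|\le\eta R}O_vJ_0.$$
Split $K=\sum_dK_d$ over symmetric dyadic shells $|v|\asymp d$, the first term containing all $v$ at bounded distance. Each $K_d$ is a vector of size $Cd$. By (4.2), (4.5) and Lemma 2.2, its norm is $\lesssim d^{1-x}$.

Choose $z_d$ so that $\langle\mathsf AK_d-z_dJ_1;P=2\rangle=0$ on the torus of side $4R$. Proposition 3.1 with exponent $1-\omega$, together with (4.1), gives $|z_d|\lesssim R^\omega d^{2-x}$. With exponent $x-1$, it then gives
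$$\|\mathsf AK_d-z_dJ_1\|_{C\eta R}\lesssim R^{1-x+\omega}.$$
Summing over $d$, with $z=\sum_dz_d$,
$$\|\mathsf AK-zJ_1\|_{C\eta R}\lesssim R^{-1-2\omega}.$$

Finally, differentiate the identity (4.1) for $J_1$. Its right side has derivative $O(R^{1-x})$. Its left side has derivative $z\langle J_1;P=2\rangle+O(R^{-1-2\omega})$. Hence $|z|\lesssim R^{-2\omega}$, and so $\|\mathsf AK\|_{C\eta R}\lesssim R^{-1-2\omega}$. Lemma 2.2 completes the proof. ∎

## 5 Convergence of the height function

### 5.1 Proof of Theorem 1.1

In Theorem 4.1, consecutive normalizing constants have ratio $1+o(R^{-2})$. They may therefore be replaced by their limit $\kappa$. Part (i) follows from (G2) without currents, Fourier inversion and Scheffé's lemma.

For (ii), condition on the periods and let $\tilde h=\mathsf A^2h$. Then $\tilde h-h$ is bounded, and tends to zero against smooth test functions. Consider
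$$F=\mathbb E\prod_{i=1}^k\big(\tilde h(u_i)-\tilde h(u_i')\big).$$
As in [Ken], write each factor as a sum of currents along a path. If the $2k$ points are macroscopically separated, the paths can be too. Then $F$ converges to its Gaussian value by (G2).

If the points have minimal distance $\varrho$, we claim that
$$|F|\lesssim\Big(1+\log_+\frac N{1+\varrho}\Big)^k.\tag{5.1}$$
By (4.2) and Lemma 2.2, a correlation of currents is $\lesssim\prod_i(1+d_i)^{-1}$, where $d_i$ is the distance from the $i$th current to the others. It remains to choose the paths.

Choose $\ell\asymp N$ so that any two points are either much closer or much farther apart than $\ell$. In each resulting cluster, choose a unit vector $e$ with $|(u-v)\cdot e|\ge c_k|u-v|$ for all pairs, and order the points along $e$. From the $i$th point draw a ray of length $\ell$ in direction $e^\perp+i\eta e$, with $\eta$ small. At distance $t$ along a ray, the other rays are at distance $\gtrsim t+\varrho$. Join the tips by macroscopically separated paths outside these fans. Summing along the paths gives (5.1).

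The bound (5.1) is uniformly integrable in the rescaled points. So all moments of $h^\circ$ against smooth functions of mean zero converge to the Gaussian ones. For $k=2$, it also bounds the expected squared $H^{-\varepsilon}$ norm for every $\varepsilon>0$, which gives tightness. ∎

### 5.2 Proof of Corollary 1.2

Consider two currents at distance $\asymp d$, with $1\ll d\ll N$. Let $O$ be their product minus its mean on the torus of side $4Kd$. Proposition 3.1 with $x=1/2$ gives $\|O\|_{Kd}\lesssim K^{-1/2}d^{-2}$. By Lemma 2.2, the same bound holds for the balanced expectation of $O$ on our torus.

Letting $d$ and then $K$ tend to infinity, the correlation of the two currents equals that of the planar GFF up to $o(d^{-2})$. At all distances it is $O(d^{-2})$.

Write $\mathbb E[(\tilde h(u)-\tilde h(v))^2]$ as a double sum of currents, along the two halves of a rhombus with diagonal $[u,v]$. The errors sum to $o(\log|u-v|)$. The main term is $\frac1\pi\cdot\frac2{\pi g}\log|u-v|$. Since $h-\tilde h$ is bounded, the corollary follows. ∎

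## A Proof of Proposition 2.3

Notation in this appendix is local. Write $\mathbf c=2\cos(\gamma/2)$ and $p=\pi/\gamma$, so that $g=1-1/p$. Constants are uniform for $(\gamma,\varphi)$ in compact subsets of $(0,\pi)\times\mathbb R$. Rows with non-zero labels, or with increments other than $\pm1$, lie in the kernel of the transfer matrix and are discarded.

We first show that every low eigenvalue is close to an explicit discrete set. We then find the multiplicities by deforming to free fermions.

### A.1 Preliminaries

Put $s(x)=\sinh(x/p)$ and
$$a(x)=\frac{s(i\pi/2+x)}{s(i\pi)},\qquad b(x)=a(-x).$$
Let $T(x)$ be the twisted six-vertex transfer matrix with weights $(a(x),b(x),1)$, acting on the spins $\sigma_j=-\nabla_1h$. Our matrix is proportional to $T(0)$.

We use the following classical facts [Bax]. The $T(x)$ commute, $T(x)^*=T(\bar x)$, and $T(i\pi/2)=e^{2\pi i\varphi n/N}S$. A diagonal unitary conjugation moves the twist to any single edge. Then $T=e^{i\pi\varphi}\mathcal A+e^{-i\pi\varphi}\mathcal D$, where $\mathcal A,\mathcal B,\mathcal C,\mathcal D$ are the entries of the monodromy matrix.

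On $\operatorname{Im}x=\pi/2$, the vertex matrix is $|a|$ times a unitary matrix. So these entries have norm at most $|a|^N$ there.

By spin reversal, assume $n\ge0$. Until the end of Section A.3, assume also that $p$ is irrational and $\varphi\notin\mathbb Z+\mathbb Z/p$. The resulting uniform statements about eigenvalues extend by continuity.

Every joint eigenvalue $\Lambda(x)$ satisfies Baxter's equation
$$(-1)^{N/2-n}\Lambda(x)Q(x)=e^{i\pi\varphi}a^NQ(x-i\pi)+e^{-i\pi\varphi}b^NQ(x+i\pi),\qquad Q(x)=\prod_{j=1}^{N/2-n}s(x-z_j).\tag{A.1}$$
Indeed, for generic anisotropy, twist and inhomogeneities, Bethe vectors form a basis of each eigenspace of $n$ [TV, Section 4]. A limit of their normalized functions $Q$ is a non-zero solution. It has full degree: otherwise, comparing leading terms at $\pm\infty$ would give $\cos(\pi\varphi\pm\gamma n)=\cos(\pi\varphi\pm\gamma(n+2k))$ for some $k\ge1$.

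The roots lie on the cylinder $\mathbb C/i\pi p\mathbb Z$. Since (A.1) is a real equation, we may take them to be symmetric under conjugation. Define
$$\mathfrak a(x)=e^{-2\pi i\varphi}\Big(\frac ba\Big)^N\frac{Q(x+i\pi)}{Q(x-i\pi)}.$$
Then $\mathfrak a(z_j)=-1$ whenever $\operatorname{Re}z_j\ne0$. For if one of $z_j\pm i\pi$ were also a root, (A.1) would produce infinitely many roots.

Let $\rho(x)=1/(2\pi\cosh x)$ and $e(x)=-2\arctan e^{-x}$, so that $e'=2\pi\rho$. For $k=1,2$, define odd functions by
$$e^{i\vartheta_k(x)}=\frac{s(ik\pi/2-x)}{s(ik\pi/2+x)}.$$
They extend analytically to both half-cylinders $\pm\operatorname{Re}x>0$. The function $\vartheta_2$ is monotone on $\mathbb R$ and tends exponentially fast to $\vartheta_\infty=\pi(2g-1)$. The Fourier transform of $\vartheta_k'/2\pi$ is $\sinh((p-k)\pi\xi/2)/\sinh(p\pi\xi/2)$. This gives Hulthén's identity
$$\vartheta_1-\vartheta_2*\rho=e+\pi/2.\tag{A.2}$$

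Let $\mathcal U=\rho*\log|s|$ and $\eta=\frac\pi{20}\min(1,p-1)$. By (A.2), the function $\log|a(x)|+\mathcal U(x-i\pi)-\mathcal U(x)$ on $\operatorname{Im}x\ge0$ has zero normal derivative on $\mathbb R$. Its even extension is $\log|\kappa|$ for an even function $\kappa$, analytic on $|\operatorname{Im}x|<\pi/2+2\eta$ and positive on $\mathbb R$. We have $|\kappa|=|a|$ on $\operatorname{Im}x=\pi/2$.

Put $t=\Lambda/\kappa^N$. At $x=0$ this is the normalization in Proposition 2.3. The *energy*
$$E=\frac N{2\pi}\,\partial_y\log|t(iy)|\Big|_{y=\pi/2}$$
is the corresponding eigenvalue of the rescaled XXZ Hamiltonian
$$\mathbf H=-\frac{N\gamma}{2\pi^2\sin\gamma}\sum_j\Big(e^{2\pi i\varphi/N}\sigma_j^-\sigma_{j+1}^++\text{h.c.}-\frac{\cos\gamma}2\sigma_j\sigma_{j+1}\Big)+\text{const}.$$

### A.2 A priori bounds

Let $\nu=\sum_j\delta_{z_j}$ and $\mu=N\rho\,dx-\nu$. The total mass of $\mu$ is $n$. Let $\Sigma$ be the strip $|\operatorname{Im}x|<\pi/2$. Define
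$$A=\sum_j\operatorname{dist}(z_j,\mathbb R)+\sup_{\|F\|_{C^4}\le1}\Big|\int F\,d\mu\Big|,$$
$$\mathfrak m=N\sum_{z\in\Sigma:\ t(z)=0}\frac{\cos\operatorname{Im}z}{\cosh\operatorname{Re}z}+N\int_{\partial\Sigma}\frac{\log^-|t|}{\cosh\operatorname{Re}z}\,|dz|.$$

**Lemma A.1.** *Every joint eigenvalue satisfies*
$$A\lesssim\sqrt{1+\mathfrak m},\qquad c\,\mathfrak m-C\le E\le C(1+\mathfrak m),\qquad N\log|t(0)|\le C-cE.$$

*Proof.* **Step 1: bounds in terms of $A$.** On $\mathbb R$ we have $\mathfrak a=e^{i\Theta}$, where
$$\Theta=Ne+\theta,\qquad\theta=\vartheta_2*\mu-2\pi\varphi-\pi n.$$
Then $\int|\theta'|\lesssim A$. Indeed, each root at distance at least $\eta$ from $\mathbb R$ contributes $O(1)$. For the rest, convolution with $\vartheta_2'$ maps bounded functions to functions with bounded derivatives near $\mathbb R$.

Put $v=\log|Q|-N\mathcal U$ and $D(w)=v(w+i\pi)-v(w-i\pi)$. For $w=x+iy$ with $0<y<\pi/2+2\eta$, continuing (A.2) gives
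$$\log|\mathfrak a(w)|=D(w)-N\big[G(y)-G((y-\pi(p-1))^+)\big],\qquad G(y)=\operatorname{artanh}\frac{\sin y}{\cosh x}.$$
The second $G$ appears when $w+i\pi$ crosses the real line of the cylinder. For $y\ge\eta/2$, the bracket is $\gtrsim1/\cosh x$.

Mollify $v$ at scale $\epsilon$. The mollified $D$ is $O_\epsilon(A)$. The local $L^1$ error is $O(\epsilon^2)$ times the local mass of $|\mu|$, which is $\lesssim A+N/\cosh x$. So the mean of $|D|$ over a disc of radius $\eta/2$ is at most $C_\epsilon A+C\epsilon^2N/\cosh x$.

By (A.1), the analytic function $Y(x)=t(x+i\pi/2)t(x-i\pi/2)-1$ satisfies
$$1+Y(x)=\big(1+\mathfrak a(x+i\pi/2)\big)\big(1+\overline{\mathfrak a(\bar x+i\pi/2)}\big).$$
Subharmonicity of $\log|Y|$ gives
$$|Y(x)|\le\exp\big(C(1+A)-cN/\cosh\operatorname{Re}x\big)\qquad(|\operatorname{Im}x|\le\eta).\tag{A.3}$$
The same bound holds for $\mathfrak a(w)$ when $\eta\le\operatorname{Im}w\le\pi/2+\eta$ and there is no pole within distance $\eta/2$.

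Also, $Y$ vanishes to order at least $N/2$ at $0$, and is $O(C^N)$ nearby. So $|Y(x)|\le(C|x|)^{N/2}$ near $0$.

On $\partial\Sigma$ we have $|t|^2=1+Y\le4$. Hence (A.3) gives
$$\beta:=N\int_{\partial\Sigma}\frac{\log^+|t|}{\cosh\operatorname{Re}z}\,|dz|\lesssim1+A.$$

**Step 2: the Poisson–Jensen formula.** Since $\log|t|=O(|x|)$ at infinity, this formula represents $\log|t|$ in $\Sigma$ by its zeros and boundary values. Near $i\pi/2$ there are no zeros and the boundary values are negligible, by the bound on $Y$ near $0$. Comparing kernels gives
$$c\,\mathfrak m-C(1+\beta)\le E\le C(1+\mathfrak m),\qquad N\log|t(0)|\le C\beta-c\,\mathfrak m.$$
It therefore suffices to prove the bound on $A$.

Let $B_k$ be the probability density with Fourier transform $(1+\xi^2/4)^{-k/2}$, so that $B_2=e^{-2|x|}$. The same formula gives, on $\mathbb R$,
$$B_2*\log^-|t|(x)\lesssim\mathfrak m\cosh x/N.\tag{A.4}$$
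We also have
$$B_2*\log|1+\mathfrak a|(x)\le C\tau^{1/2},\qquad\tau=(1+A)\cosh x/N.\tag{A.5}$$
To see this for $\tau<1$, truncate $\log|1+e^{i\Theta}|$ below at $\log\tau$. Its mean in $\Theta$ is then $O(\tau)$. Multiply the centred function by $1=(\Theta'-\theta')\cosh(\cdot)/N$, and integrate the first term by parts. The result is $O(\tau\log(2/\tau))$.

**Step 3: counting roots.** Put $k(w)=\frac12\log|s(w+i\pi)s(w-i\pi)/s(w)^2|$. On $\mathbb R$, (A.1) reads
$$\int k(\cdot-z)\,d\mu(z)=\log|1+\mathfrak a|-\log|t|.$$
Let $\omega_z$ and $\mathcal G$ be the harmonic measure and Green function of the cylinder cut along $\mathbb R$. With $\tilde\mu=N\rho-\sum_j\omega_{z_j}$, this becomes
$$k*\tilde\mu+\Gamma=\log|1+\mathfrak a|-\log|t|,\qquad\Gamma(x)=\tfrac12\sum_{j,\pm}\mathcal G(z_j,x\pm i\pi)\ge0.\tag{A.6}$$

Let $f=B_3*\tilde\mu$. The Fourier transform of $k$ satisfies
$$2\pi/\hat k(\xi)=\xi\coth(\pi\xi/2)+\xi\coth(\pi(p-1)\xi/2).$$
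Hence $B_2*k*\tilde\mu=\hat k(0)\,k_1*f$, where $k_1$ has total mass $1$, and both $\hat k_1$ and $1/\hat k_1$ are constants plus $H^1$ functions. So convolution with $k_1$ is invertible on $L^1$, and $|k_1|$ has a finite moment of order $1/4$.

Let $w$ equal $1$ on $[-X,X]$ and decrease linearly to $0$ over a length $\ell$. Its commutator with $k_1*$ has norm $O(\ell^{-1/4})$ on $L^1$. Put $\Gamma'=B_2*\Gamma/\hat k(0)$. From (A.4)–(A.6) and $f\le NB_3*\rho$, we get
$$k_1*(wf)+w\Gamma'\le u_1,\qquad(1-w)f\le u_2,$$
with $u_1,u_2\ge0$ and
$$\int(u_1+u_2)\le C\ell^{-1/4}\|f\|_1+C_\ell\,\Xi,\qquad\Xi=Ne^{-X}+\frac{\mathfrak me^X}N+\Big(\frac{(1+A)e^X}N\Big)^{1/2}.$$

The integrals of the two left sides add up to $n+\int w\Gamma'$, and $n\ge0$. Therefore $\int w\Gamma'$, and the integrals of the slack in both inequalities, are at most $\int(u_1+u_2)$. Inverting $k_1$ and fixing $\ell$ large, we obtain $\|f\|_1+\int w\Gamma'\lesssim\Xi$.

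Each root with $|\operatorname{Re}z_j|\le X$ contributes $\gtrsim\operatorname{dist}(z_j,\mathbb R)$ to $\int w\Gamma'$. The number of other roots is $\lesssim Ne^{-X}+\|f\|_1$. Finally, for $\|F\|_{C^4}\le1$ we have $|\int F\,d\tilde\mu|\lesssim\|f\|_1$ and $|\omega_z(F)-F(z)|\lesssim\operatorname{dist}(z,\mathbb R)$. Thus $A\lesssim\Xi$.

Choose $e^X=N/\sqrt{1+\mathfrak m}$ to conclude. If this gives $X<0$, use the trivial bound $A\lesssim N$. ∎

From now on $E\le K$, and constants depend on $K$. In particular $A$, $\mathfrak m$ and $n$ are bounded.

**Lemma A.2.** *There are $\epsilon=\pm1$ and bounded real numbers $\hat\delta_\pm$ such that, for $|\operatorname{Im}x|\le\pi/2+\eta$ and $|\operatorname{Re}x|\le\log N-C$,*
$$\log(\epsilon t(x))=-\frac{2\pi}N\big(\hat\delta_+e^x+\hat\delta_-e^{-x}\big)+O\big(N^{-2}\cosh^2\operatorname{Re}x\big).\tag{A.7}$$

*Proof.* There are no zeros of $t$ in this region. Near $\partial\Sigma$ this follows from (A.3), and elsewhere from the bound on $\mathfrak m$.

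Factor $t$ as a Blaschke product times an outer function in the half-plane $\operatorname{Re}e^x>0$. Expand to first order in $e^x$ the contributions of the zeros and boundary points to the right of the region. Expand those to the left in $e^{-x}$. Their total weight is $(\mathfrak m+\beta)/N$, so this gives (A.7). The remaining boundary values are analytic and $O(e^{-cN/\cosh\operatorname{Re}x})$, and obey the same expansion.

The constant factor is $\pm1$ because $t$ is real on $\mathbb R$. The definition of $Y$ extends the estimate across $\partial\Sigma$. ∎

Write the eigenvalue of $S$ as $\epsilon e^{2\pi il/N}$ with $l$ bounded. Evaluating (A.7) and its derivative at $i\pi/2$ gives
$$\hat\delta_+-\hat\delta_-=-n\varphi-l+O(1/N),\qquad\hat\delta_++\hat\delta_-=E+O(1/N).\tag{A.8}$$

### A.3 Quantization of the energy

**Lemma A.3.** *There are bounded integers $m,k$ such that*
$$E=E_{m,k}+O(N^{-\delta}),\qquad E_{m,k}:=\frac{gn^2}2+\frac{(m+\varphi)^2}{2g}+k-\frac1{12}.$$

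*Proof.* We sum the Bethe equations over the roots to the right of a cut, in the spirit of [DdV]. Call an error *negligible* if it is smaller than every power of $N$.

**Choice of the cut.** Only boundedly many roots are at distance at least $\eta$ from $\mathbb R$. Choose an interval $I_0\subset[\frac13\log N,\frac23\log N]$, of length $c\log N$, which stays at distance $1$ from their real parts. Let $x_0$ be its centre.

On $I_0+i[-5\eta,5\eta]$, the derivative $\Theta'=N/\cosh x+O(1)$ has positive real part. So $\mathfrak a=-1$ has only real solutions there. Since $t\ne0$, the roots with real part in $I_0$ are exactly the real solutions of $\Theta\in\pi+2\pi\mathbb Z$, and they are simple.

Let $\psi$ be a smooth cutoff in $I_0$, equal to $1$ except near its ends. Put
$$\bar\mu=(1-\psi)\mu-\psi\theta'\,dx/2\pi,\qquad\bar\nu=N\rho\,dx-\bar\mu.$$
By Poisson summation, replacing $\mu$ by $\bar\mu$ against smooth functions costs a negligible error. Thus, on $I_0$,
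$$\theta'=-\tfrac1{2\pi}\vartheta_2'*(\psi\theta')+O(e^{-c\operatorname{dist}(\cdot,\partial I_0)}).$$
The kernel has $L^1$ norm $|2g-1|<1$ and exponential tails. Hence $\theta'=O(N^{-\delta})$ on the middle half of $I_0$.

Let $\mathcal R$ and $\mathcal L$ be the half-cylinders to the right and left of $x_0$. For an integer $m$, put $c_m=-2\pi(\varphi+m)-\pi n$ and $u=\Theta/2\pi-m$. Define
$$\mathcal S=\int_{\mathcal R}\big(N(\vartheta_1-\tfrac\pi2)+c_m\big)\,d\bar\nu-\int_{\mathcal R}\int_{\mathcal L}\vartheta_2(z-y)\,d\bar\nu(y)\,d\bar\nu(z).$$
We evaluate $\mathcal S$ in two ways.

**First evaluation.** Let $\chi$ increase smoothly from $0$ to $1$ on $[x_0,x_0+1]$. At every root with $\chi(\operatorname{Re}z_j)>0$, the value $u(z_j)$ is a half-integer. View $\chi$ as a function of $u$, and choose $m$ so that $\sum_j\chi(\operatorname{Re}z_j)$ equals the sum of $\chi$ over the negative half-integers. Modulo $1$, and up to a negligible error, Euler–Maclaurin then gives
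$$\sum_j\chi(\operatorname{Re}z_j)\,u(z_j)\equiv\sum_{u\in\frac12+\mathbb Z,\ u<0}u\,\chi=\int_{-\infty}^0u\,\chi\,du-\frac1{24}.$$
Since $\vartheta_2$ is odd, the interactions within $\mathcal R$ cancel. Replace $\nu$ by $\bar\nu$, and then $\chi$ by $\mathbf 1_{\mathcal R}$. With $n_+=\theta(x_0)/2\pi-m$ we obtain, up to negligible errors,
$$\bar\mu(\mathcal R)=n_+,\qquad\mathcal S\equiv-\frac{(Ne(x_0)+2\pi n_+)^2}{4\pi}-\frac\pi{12}\pmod{2\pi}.\tag{A.9}$$

In particular $n_+$ is bounded. Since $\bar\mu$ is small near the cut,
$$2\pi n_+=\vartheta_\infty(n-2n_+)+c_m+O(N^{-\delta}).\tag{A.10}$$
Thus $m$ is bounded, and $n_+=(gn-(n+m+\varphi))/2g+O(N^{-\delta})$.

**Second evaluation.** Put
$$\Psi(z)=-\frac1{2\pi i}\int_{x_0-i\pi}^{x_0+i\pi}e(w)\frac{s'}s(w-z)\,dw.$$
For real $z$, close the contour to the right and use $e(w\pm i\pi)=-e(w)$. This gives
$$\Psi(z)=e(z)\mathbf 1_{z>x_0}+\frac1{2\pi}\int_{x_0}^\infty e(x)\vartheta_2'(x-z)\,dx.$$

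Now expand $\mathcal S$ using $\bar\nu=N\rho-\bar\mu$. By (A.2), the coefficient of $N\,d\bar\mu(z)$ is $-\Psi(z)-e(x_0)\vartheta_2(x_0-z)/2\pi$ for real $z$. By analyticity the same holds throughout $\mathcal R$ and $\mathcal L$. In the term quadratic in $\bar\mu$, replace $\vartheta_2$ by $\vartheta_\infty$ and use (A.10). The result is
$$\mathcal S=-\frac{N^2e(x_0)^2}{4\pi}-Ne(x_0)n_+-N\int\Psi\,d\bar\mu-(2\pi+\vartheta_\infty)n_+^2+O(N^{-\delta}).$$
Comparing with (A.9),
$$-\frac N{2\pi}\int\Psi\,d\bar\mu\equiv gn_+^2-\frac1{24}+O(N^{-\delta})\pmod1.\tag{A.11}$$

**Identification of the left side.** Let $q(w)=-\int\frac{s'}s(w-z)\,d\bar\mu(z)$. Near $\operatorname{Re}w=x_0$, for $\eta\le\operatorname{Im}w\le\pi/2$, the function $\mathfrak a$ is negligible. So (A.1) gives
$$(\log t)'(w)=q(w-i\pi)-q(w)$$
up to a negligible error. Both sides continue analytically, with polynomial bounds, to $|w-x_0|<4\eta$, because $\bar\mu$ has an analytic density there. By the three circles theorem, the identity holds down to the real axis. Its conjugate holds below. Therefore, up to a negligible error,
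$$\int_{x_0-i\pi/2}^{x_0+i\pi/2}e\,(\log t)'\,dw=-\int_{x_0-i\pi}^{x_0+i\pi}e\,q\,dw=-2\pi i\int\Psi\,d\bar\mu.$$
By (A.7), the first integral is $4\pi^2i(\hat\delta_++O(N^{-1/3}))/N$. So the left side of (A.11) is $\hat\delta_++O(N^{-1/3})$. Rename $n+m$ as $m$ and apply (A.8). ∎

### A.4 Multiplicities: proof of (a) and (c)

Fix $n,\epsilon,l$. The corresponding eigenspace of $n$ and $S$ does not depend on $(\gamma,\varphi)$. On it, the eigenvalues of $\mathbf H$ below $K$ are uniformly close to finitely many of the functions $E_{m,k}(\gamma,\varphi)$.

To follow one of these functions over a rectangle of parameters, take $K$ larger than its maximum. Away from crossings with the others, the number of eigenvalues near it is locally constant for large $N$, by continuity.

We claim that this number is also unchanged when $\varphi$ passes a crossing $\varphi_0$ at energy $E_0$. We have $\|\partial_\varphi^2\mathbf H\|\le C$, and $\mathbf H\ge-C$ by Lemma A.1. Taylor's formula at $\varphi\pm1$ then gives
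$$\pm\partial_\varphi\mathbf H\le\mathbf H+C.$$
So the resolvent expansion around the cluster at $E_0$ converges uniformly in $N$. At $\varphi_0+u$, the eigenvalues in the cluster are
$$E_0+u\lambda_i+O(u^2)+o(1),$$
where the $\lambda_i$ are the eigenvalues of $\partial_\varphi\mathbf H$ compressed to the cluster. Crossing functions have distinct slopes $(m+\varphi_0)/g$. So, on either side, the multiplicity of $E_{m,k}$ is the number of $\lambda_i$ near its slope. This proves the claim.

The multiplicities are thus those at $\gamma=\pi/2$. There, the Jordan–Wigner transformation gives $N/2+n$ free fermions with energies proportional to $-\cos(\xi-2\pi\varphi/N)$. A state of bounded energy is an interval of momenta centred at $-2\pi m/N$, modified at its two ends by partitions of $k_+$ and $k_-$. It has
$$E=E_{m,k_++k_-}+o(1),\qquad\epsilon=(-1)^m,\qquad l=nm-k_++k_-.$$
Together with (A.7) and (A.8), this proves (2.2). With the rate in Lemma A.3, it also proves (c).

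It remains to bound the tails. Boundedly many eigenvalues have $E\le K$, and the others satisfy $|t(0)|\le e^{(C-cK)/N}$. Let $N'=2\lceil N/4\rceil$, and take $K$ large. Using the symmetry $Z(N,M)=Z(M,N)$,
$$Z(N,N)\le C+\tfrac12Z(N,N')=C+\tfrac12Z(N',N)\le2C+\tfrac14Z(N',N').$$
So $Z(N,N)$ is bounded. By monotonicity of $Z^{1/NM}$, so is $Z(N,M)$ for even $M\asymp N$. This also bounds $\operatorname{Tr}T_\varphi^M$, since the weights are positive. Halving $M$ and using the bound on $|t(0)|$ once more shows that the eigenvalues with $E>K$ contribute uniformly little. This proves (a).

### A.5 Chirality: proof of (b)

Between levels with different parities of $m$, the averaging in $J$ makes the matrix elements $O(N^{-12})$. So take two joint eigenvectors with the same parity, and with values of $l$ differing by $k$. Let $[X]$ denote the matrix element of $X$ between them, and $\Delta t$ the difference of their eigenvalues. Normalize $T(x)$ by $\kappa(x)^N$.

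Let $D_j(x)$ be $T(x)$ with the vertical increment $\alpha_j$ inserted. With the twist moved to that edge, it is $e^{i\pi\varphi}\mathcal A-e^{-i\pi\varphi}\mathcal D$. By the Yang–Baxter relation, the $\mathcal A(x)$ commute, the $\mathcal D(x)$ commute, and
$$[\mathcal A(x),\mathcal D(x')]=\pm\frac{s(i\pi)}{s(x-x')}\big(\mathcal C(x')\mathcal B(x)-\mathcal C(x)\mathcal B(x')\big).$$
Take $x_\pm=\pm(\log N-L)+i\pi/2$, with $L$ large and fixed. Then
$$\|D_j(x_\pm)\|\le2,\qquad\|T(x_+)D_j(x_-)-D_j(x_-)T(x_+)\|\to0.\tag{A.12}$$
By (A.7), $|\Delta t(x_\pm)|$ is bounded below whenever the two levels have different $\delta_\pm$.

Let $\hat D=N^{-1}\sum_je^{-2\pi ikj/N}D_j$. For $k\ne0$, it is the commutator of $T$ with the $k$th Fourier coefficient $\hat h$ of $h^\circ$ along the row, up to sign. So $[\hat D(x)]=\pm\Delta t(x)[\hat h]$. For $k=0$, it is $\partial_\varphi T/i\pi$. In both cases, commutativity of the $T(x)$ gives
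$$\Delta t(x')\,[\hat D(x)]=\Delta t(x)\,[\hat D(x')].\tag{A.13}$$

If $k\ne0$, the levels differ in $\delta_+$ or in $\delta_-$. So $[\hat h]$ is bounded by (A.12), and therefore so is $N[\sigma_j]$. If $k=0$, then $N[\sigma_j]=[2n]$. This bounds the matrix elements of $NJ_1$.

Finally, suppose that the levels differ in both $\delta_+$ and $\delta_-$. Then (A.12) gives $[\hat D(x_-)]\to0$, so $N[\sigma_j]\to0$. Since $N\Delta t(0)$ is bounded, (A.13) also gives $N[\hat D(0)]\to0$. Hence $J$ is chiral. ∎
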